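\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\xcal}{\mathcal{X}}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\tfr}{\mathfrak{t}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
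\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\title[K-stability of extremal metrics of Poincar\'e type]{Bergman kernels, K-stability and uniqueness of extremal metrics of Poincar\'e type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a polarized manifold $(X,L)$. We prove that if $X\setminus D$ carries an extremal K\"ahler metric of Poincar\'e type in $c_1(L)$, then $(X,D,L)$ is relatively K-polystable, as conjectured by Sz\'ekelyhidi, and the metric is unique up to automorphisms of $(X,D)$. The proof moves the shells on which the Bergman kernel concentrates near $D$ and averages over their positions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A hermitian holomorphic line bundle $(F,e^{-\Phi})$ over an $n$-dimensional K\"ahler manifold $(M,\omega)$ determines a Hilbert space, consisting of the square integrable holomorphic $n$-forms with values in $F$. If $(f_j)$ is an orthonormal basis, the Bergman kernel $\rho$ is the function given by
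$$\rho\,\frac{\omega^n}{n!}=\sum_j(\sqrt{-1})^{n^2}f_j\wedge\bar f_j\,e^{-\Phi}.$$
Suppose that $M$ is compact and $F$ is the $k$-th power of a line bundle with curvature $\omega$. The expansion of Tian, Catlin, Zelditch and Lu (see \cite{MM}) then reads
\begin{equation}\label{eq-tyz}
\rho=k^n-\tfrac12Sk^{n-1}+O(k^{n-2}),
\end{equation}
where $S$ is the scalar curvature. Donaldson \cite{Don01,Don05} used this expansion to study the uniqueness of metrics of constant scalar curvature (cscK), and to show that their existence implies K-semistability. In the compact case it is now known that extremal metrics are unique up to automorphisms \cite{BB} and that they force relative K-polystability \cite{Stoppa,StSz,BDL}.

Let $X$ be a projective manifold of dimension $n$, $L$ an ample line bundle, and $D=D_1+\dots+D_\ell$ a reduced simple normal crossing divisor. Put $M=X\setminus D$. A K\"ahler metric on $M$ is of Poincar\'e type if it has a cusp transverse to each $D_i$; the precise definition is recalled in section \ref{sec-setup}. The basic example is the Cheng-Yau metric, for $L=K_X+D$. For smooth $D$, Sz\'ekelyhidi \cite[Chapter 3]{Sz} conjectured that the existence of an extremal metric with such cusps is equivalent to a relative K-polystability of $(X,D,L)$. His condition has two parts. The first is the positivity of a modified Futaki invariant on all test configurations other than products. The second is a numerical inequality along $D$.

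Auvray \cite{Au13,Au18} showed that the numerical inequality is necessary. The necessity of the first part has been known in special cases. For $L=K_X+D$ it can be checked algebraically \cite{OS}, and toric test configurations of toric pairs were treated by Apostolov-Auvray-Sektnan \cite{AAS}. Sun-Sun \cite{SS} deduced K-semistability from the hyperbolic metric when $n=1$, and conjectured the corresponding statement for cscK metrics in higher dimensions. Aoi \cite{Aoi} proved semistability for cscK metrics when $D\in|L|$ is smooth and neither $D$ nor $(X,D)$ has holomorphic vector fields. Uniqueness was proved by Auvray \cite{Au17} for cscK metrics when $K_X+D$ is ample. It was proved by Xu-Zheng \cite{XZ} and Xu \cite{Xu} for smooth $D$ under additional hypotheses, such as the absence of holomorphic vector fields on $D$. See also \cite{Xiao} for the K-energy in the presence of cusps.

Our main result settles the necessity in general. We write $\DF$ for the Donaldson-Futaki invariant of the pair, with $D$ counted with coefficient one, and $\langle\lcal,\xi\rangle$ for Sz\'ekelyhidi's pairing of a test configuration with a vector field. All test configurations are normal and ample.

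\begin{theo}\label{thm-main-stable}
Suppose that $M$ carries an extremal metric of Poincar\'e type in $c_1(L)$. Let $\xi$ be its extremal vector field and $T$ the compact torus generated by $\xi$. Then every $T$-equivariant test configuration $(\xcal,\lcal)$ satisfies
$$\DF(\xcal,\lcal)+\langle\lcal,\xi\rangle\geq0.$$
Equality holds if and only if $(\xcal,\lcal)$ is the product configuration of a $\C^*$-action on $(X,D)$ commuting with $T$. In particular, if the metric is cscK, then $(X,D,L)$ is K-polystable.
\end{theo}

The same method gives uniqueness.

\begin{theo}\label{thm-main-unique}
Let $\omega_0$ and $\omega_1$ be extremal metrics of Poincar\'e type in $c_1(L)$. Then $\omega_0=g^*\omega_1$ for some $g$ in the identity component of $\operatorname{Aut}(X,D)$.
\end{theo}

It also extends Donaldson's lower bound for the Calabi functional \cite{Don05}. Let $\bar S$ be the average scalar curvature and $\|\lcal\|$ the $L^2$-norm of a test configuration.

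\begin{theo}\label{thm-main-calabi}
For every metric of Poincar\'e type in $c_1(L)$ and every test configuration,
$$\|S-\bar S\|_{L^2}\,\|\lcal\|\geq-\DF(\xcal,\lcal).$$
\end{theo}

\begin{rem}
\begin{itemize}
\item The components of $D$ may intersect, and nothing is assumed about vector fields on $D$ or on $X$.
\item A test configuration which is equivariant for a maximal torus containing $T$ is $T$-equivariant. So theorem \ref{thm-main-stable} and Auvray's inequality together give the implication from existence to stability in Sz\'ekelyhidi's conjecture.
\item We do not treat non-algebraic K\"ahler classes, nor the converse implication. Already for $D=\emptyset$ the converse requires a stronger notion of stability, see \cite{Tru,Pap}.
\end{itemize}
\end{rem}

The obstacle to a proof by Bergman kernels is that \eqref{eq-tyz} is false near $D$. For curves this is described in \cite{SS,AMM}. Our starting point is the article \cite{Sun} of J. Sun on the Cheng-Yau metric. Sun expands sections in powers of the coordinate normal to $D$, and shows that the $a$-th mode has its mass on a thin shell where $-\log d(\cdot,D)^2$ is about $2k/a$. For $a$ well below $\sqrt k$ the shells are separated, so the kernel is large on them and negligible between them. These oscillations carry far more mass than the term $Sk^{n-1}$ that we need to see.

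The position of a shell is determined by the exponent of its mode, and this exponent can be shifted. Let $\sigma_i=-\log|s_i|^2$, where $s_i$ is a defining section of $D_i$ measured in a smooth metric, and let $\sigma=\sum\sigma_i$. Let $e^{-\phi}$ be a metric on $L$ whose curvature $\omega$ is of Poincar\'e type. For $\theta\in(0,1)^\ell$ put $\sigma_\theta=\sum\theta_i\sigma_i$, and let $\rho_{k,\theta}$ be the Bergman kernel of $M$ for $\Phi=k\phi+\sigma_\theta$. On the punctured disk with $\phi=-\log\sigma$, the forms $z^{a-1}dz$ are orthogonal, and
$$\rho_{k,\theta}=\frac{\sigma^{k+2}}{k!}\sum_{a\geq0}(a+\theta)^{k+1}e^{-(a+\theta)\sigma}.$$
The $a$-th shell now lies at $\sigma\approx k/(a+\theta)$. As $\theta$ goes from $0$ to $1$, each shell moves to the place of the next one, and
$$\int_0^1\rho_{k,\theta}\,d\theta=\frac{\sigma^{k+2}}{k!}\int_0^\infty y^{k+1}e^{-y\sigma}dy=k+1.$$
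Since $S=-2$ here, this is exactly \eqref{eq-tyz}. The next theorem says that the shells sweep the cusps evenly in general. We write $\Theta_\theta=dd^c\sigma_\theta$ on $M$, and $\Lambda$ for the trace with respect to $\omega$.

\begin{theo}\label{thm-main-sweep}
Let $\omega$ be any metric of Poincar\'e type in $c_1(L)$. Uniformly in $\theta$ and on the set $\{\sigma\leq k^{1/3}\}$,
$$\rho_{k,\theta}=k^n+(\Lambda\Theta_\theta-\tfrac12S)k^{n-1}+O(k^{n-2}).$$
Uniformly on all of $M$,
$$\int_{(0,1)^\ell}\rho_{k,\theta}\,d\theta=k^n+O(k^{n-1}(\log k)^4).$$
\end{theo}

The Hilbert spaces for different $\theta$ have the same underlying vector space. Positivity of direct images gives an inequality for each $\theta$, in the manner of Berndtsson \cite{Bo}. These inequalities are linear in $\rho_{k,\theta}$, so they can be averaged. A discrete relative of this averaging was used by Ross-Thomas \cite{RT} to cancel the oscillation of Bergman kernels on orbifolds.

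For the equality case and for uniqueness, we apply the averaged inequality to compactly supported perturbations of the extremal metric. This takes the place of the twisted equations in \cite{BB,BDL}. It does not require inverting the Lichnerowicz operator, which is why vector fields on $D$ cause no difficulty.

The article is arranged as follows. Section \ref{sec-setup} collects the facts we need about Poincar\'e type metrics, test configurations and geodesics. Theorem \ref{thm-main-sweep} is proved in section \ref{sec-sweep}. In section \ref{sec-lower} we derive the averaged inequalities and theorem \ref{thm-main-calabi}. Theorems \ref{thm-main-stable} and \ref{thm-main-unique} are proved in sections \ref{sec-equality} and \ref{sec-unique}.

\section{setting-up}\label{sec-setup}

\subsection{General notions}
We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\dbar$ and use additive notation for $\Q$-line bundles. A metric is written $e^{-\phi}$, and $\phi$ is called a weight. Its curvature $dd^c\phi$ represents the first Chern class. For a K\"ahler form $\omega$ we write $dV=\omega^n/n!$, $\Ric=-dd^c\log\omega^n$ and $S=\Lambda\Ric$. The letters $c,C$ denote positive constants which may change from line to line. Integrals in $\theta$ are over the unit cube.

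\subsection{metrics of Poincar\'e type}
Fix a smooth weight $\phi_X$ on $L$ with K\"ahler curvature $\omega_X$. Let $\gamma_i$ be smooth weights on $\ocal(D_i)$, so that in local frames $\sigma_i=\gamma_i-\log|s_i|^2$. After adding large constants to the $\gamma_i$, we have $\sigma_i\geq3$, and
$$\omega_P=\omega_X-\sum dd^c\log\sigma_i$$
is a complete K\"ahler metric on $M$. Following \cite{Au17}, a smooth weight $\phi$ on $L|_M$ and its curvature $\omega$ are said to be of Poincar\'e type if
$$C^{-1}\omega_P\leq\omega\leq C\omega_P,\qquad|\phi-\phi_X|\leq C\log\sigma,\qquad|\nabla^j(\phi-\phi_X)|\leq C_j\quad(j\geq1).$$
Here derivatives and norms are those of $\omega_P$. This class does not depend on the choices made. The scalar curvature is bounded, with average $\bar S=-n(K_X+D)\cdot L^{n-1}/L^n$. All powers of $\log\sigma$ are integrable, and
\begin{equation}\label{eq-thin}
\int_{\sigma>A}\log\sigma\,dV\leq C\frac{\log A}{A}\qquad(A\geq3).
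\end{equation}
We integrate by parts using Gaffney's theorem \cite{Gaf}: on a complete manifold, $\int d\alpha=0$ if $\alpha$ and $d\alpha$ are integrable.

Cover $X$ by finitely many small coordinate polydisks $U$, so that each $x\in X$ lies in one of them at $\omega_X$-distance at least $c$ from its boundary. After relabelling, $D_i\cap U=\{z_i=0\}$ for $i\leq p$, and the other components do not meet $\overline U$. Let $\widetilde U$ be the universal cover of $U\setminus D$, with deck group $\Z^p$. Around a lift $\tilde x$ of $x\in M$ we have the quasi-coordinates
$$\zeta_i=\frac{\log z_i-\log x_i}{|\log|x_i||}\quad(i\leq p),\qquad\zeta_i=z_i-x_i\quad(i>p).$$
They are defined on a ball of fixed radius. On this ball $\omega$ is uniformly positive, and the coefficients of $\omega$ and $\Theta_\theta$ are bounded with all derivatives, independently of $x$. Nontrivial deck transformations move $\tilde x$ by at least $c/\sigma(x)$.

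For small $c$, the function $w=\phi-\phi_X+c\sum\log\sigma_i$ satisfies $dd^cw\geq-\omega_X$ on $M$, and $w=o(\sigma)$. Applying the mean value inequality to $w-\epsilon\sigma$ and letting $\epsilon\to0$, we see that $w$ is bounded above. Hence $\phi$ extends to a plurisubharmonic (psh) weight on $L$, and $\phi-\phi_X\to-\infty$ along $D$. By Gaffney's theorem $\int_M\omega^n=L^n$. Since $\log\sigma$ is integrable, $\phi$ has finite energy.

We recall from \cite{BBGZ,Dar} three properties of the Monge-Amp\`ere energy $E$ on psh weights of finite energy. It is continuous along decreasing sequences. If $\phi'\leq\phi$ and $E(\phi')=E(\phi)$, then $\phi'=\phi$. And
\begin{equation}\label{eq-concave}
E(\phi')-E(\phi)\leq\int(\phi'-\phi)\frac{(dd^c\phi)^n}{n!}.
\end{equation}

\subsection{automorphisms}
Let $G$ be the identity component of the group of bundle automorphisms of $L$ which cover an automorphism of $(X,D)$. It is a linear algebraic group, and it acts on weights of Poincar\'e type. Let $G_\phi$ be the identity component of the stabilizer of such a weight $\phi$, with Lie algebra $\gfr_\phi$. It is compact, because it preserves a norm on $H^0(X,kL-D)$ for every $k$. Its complexification is $G_\phi^\C=G_\phi\exp(\sqrt{-1}\gfr_\phi)\subset G$.

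For $\eta\in\gfr_\phi$ let $g^\eta_t=\exp(\sqrt{-1}t\eta)$, let $Y_\eta$ be the real vector field on $X$ generating this flow, and put
$$m_\eta=\frac{d}{dt}\Big|_{t=0}(g_t^\eta)^*\phi.$$
This is the Hamiltonian of $\eta$, and $Y_\eta$ is a fixed positive multiple of its gradient. Since $Y_\eta$ is tangent to $D$, it has bounded length. So $m_\eta$ is bounded, and $|\eta|=\sup|m_\eta|$ is a norm on $\gfr_\phi$. The first two $t$-derivatives of $(g_t^\eta)^*\phi$ are $(g_t^\eta)^*m_\eta$ and $(g_t^\eta)^*(Y_\eta m_\eta)$. Together with \eqref{eq-concave}, used in both directions, this gives
\begin{equation}\label{eq-flow}
0\leq(g_t^\eta)^*\phi-\phi-tm_\eta\leq C|\eta|^2t^2,\qquad E((g_t^\eta)^*\phi)=E(\phi)+t\int m_\eta\,dV.
\end{equation}

Let $\LL=(\dbar\nabla^{1,0})^*(\dbar\nabla^{1,0})$ be the Lichnerowicz operator of $\omega$.

\begin{lem}\label{lem-kernel}
Let $v=O(\log\sigma)$ be a real measurable function on $M$ with $\LL v=0$ in the sense of distributions. Then $v=m_\eta$ almost everywhere, for a unique $\eta\in\gfr_\phi$.
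\end{lem}
\begin{proof}
By elliptic estimates in quasi-coordinates, $v$ is smooth and all its covariant derivatives are $O(\log\sigma)$. We may therefore integrate by parts, and we get $\dbar\nabla^{1,0}v=0$.

Let $W=\sum\phi^{i\bar j}v_{\bar j}\partial_{z_i}$, a constant multiple of $\nabla^{1,0}v$. The operator $\nabla_W+v$ lifts $W$ holomorphically to $L|_M$. In a holomorphic frame over $U$ it is $W+(v-W\phi)$. The holomorphic functions $W^i/z_i$ for $i\leq p$, $W^i$ for $i>p$, and $v-W\phi$ are all $O(\sigma^2)$, so they extend across $D$. We thus obtain an element of the Lie algebra of $G$. Since $v$ is real, the flow of its imaginary part preserves $\phi$, and this gives $\eta$.
\end{proof}

The weight $\phi$ is called extremal if $\nabla^{1,0}S$ is holomorphic. Then $S-\bar S=m_\xi$ for a unique $\xi\in\gfr_\phi$, the extremal field. It is central in $\gfr_\phi$, since $G_\phi$ preserves $S$. Hence every weight $g^*\phi$ with $g\in G_\phi^\C$ is extremal with the same field.

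We use two standard local identities \cite[Chapter 4]{SzBook}. First, $\LL$ is a real operator on $\xi$-invariant functions. Second, let $f$ be real and $\xi$-invariant, and let $S^\epsilon$, $m_\xi^\epsilon$ belong to $\phi+\epsilon f$. Then
\begin{equation}\label{eq-linear}
S^\epsilon-\bar S-m_\xi^\epsilon=-c_0\epsilon\,\LL f+O(\epsilon^2),
\end{equation}
where $c_0>0$ is a normalizing constant. The next lemma is proved by Calabi's argument \cite{Cal}.

\begin{lem}\label{lem-torus}
If $\phi$ is extremal, then a maximal torus of $G_\phi$ is a maximal compact torus of $G$.
\end{lem}
\begin{proof}
An element of the Lie algebra of $G$ acts on sections of $L$ as $\nabla_W+v$. Here $v$ is a bounded complex function with $\LL v=0$, and $v$ determines the element. If the element commutes with $\xi$, then $v$ is $\xi$-invariant, so lemma \ref{lem-kernel} applies to its real and imaginary parts. Hence the centralizer of $\xi$ has identity component $G_\phi^\C$.

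A maximal torus of $G_\phi$ contains $\exp(\R\xi)$. So any compact torus containing it lies in $G_\phi^\C$, and has dimension at most the rank of $G_\phi$.
\end{proof}

\subsection{test configurations}
We follow \cite{BHJ17}. A test configuration is a normal projective variety $\xcal$ with a $\C^*$-equivariant flat morphism $\pi:\xcal\to\PP^1$ and a $\pi$-ample linearized $\Q$-line bundle $\lcal$. Over $\PP^1\setminus0$ it is equivariantly identified with $(X,L)\times(\PP^1\setminus0)$. Let $\dcal_i$ be the closure of $D_i\times(\PP^1\setminus0)$ and $\dcal=\sum\dcal_i$. We put
$$b=\frac{\lcal^{n+1}}{(n+1)!},\qquad\DF(\xcal,\lcal)=\frac{(K_{\xcal/\PP^1}+\dcal)\cdot\lcal^n}{n!}+\bar Sb.$$
Up to a positive factor, this is the invariant defined in \cite{Sz} through weights of the $\C^*$-action.

For divisible $k$, write $\pi_*(k\lcal)=\bigoplus\ocal(\lambda_j)$. The $\lambda_j$ are the weights of the test configuration. We have $\sum\lambda_j=bk^{n+1}+O(k^n)$, and we put $\|\lcal\|^2=\lim k^{-n-2}\sum(\lambda_j-\bar\lambda)^2$, where $\bar\lambda$ is their mean.

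Let $T\subset G$ be a compact torus with Lie algebra $\tfr$. We say that a section or form $s$ has weight $\mu\in\tfr^*$ if $(g_t^\eta)^*s=e^{t\mu(\eta)/2}s$ for all $\eta\in\tfr$. A test configuration is $T$-equivariant if the action of $T^\C$ extends to it. In that case $\pi_*(k\lcal)$ splits into weight bundles, and we put
$$\langle\lcal,\eta\rangle=\lim_{k\to\infty}k^{-n-2}\sum_\mu\mu(\eta)\deg\pi_*(k\lcal)^\mu.$$
For $\eta=\xi$, whose Hamiltonian has mean zero, this is Sz\'ekelyhidi's inner product. When $\xcal$ is smooth, the equivariant Riemann-Roch theorem shows that the limit is unchanged if $k\lcal$ is twisted by a fixed $T$-linearized line bundle.

\subsection{geodesics}
Put $t=-\log|\tau|^2$. A family of weights $\psi_t$ is a subgeodesic if it is psh as a weight in $(x,\tau)$. It is then convex in $t$.

Let $\phi_0,\phi_1$ be of Poincar\'e type. The geodesic $\phi_t$, $0\leq t\leq1$, is the supremum of the subgeodesics with $\limsup_{t\to j}\psi_t\leq\phi_j$ for $j=0,1$. It is a subgeodesic, and $E(\phi_t)$ is affine \cite{Dar}. Since $d(\phi_1-\phi_0)$ is bounded, $(1-t)\phi_0+t\phi_1-Ct(1-t)$ is a subgeodesic for large $C$. So the one-sided velocities $u_0,u_1$ of $\phi_t$ at $t=0,1$ satisfy
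\begin{equation}\label{eq-barrier}
\phi_1-\phi_0-C\leq u_0\leq\phi_1-\phi_0\leq u_1\leq\phi_1-\phi_0+C
\end{equation}
on $M$. From \eqref{eq-concave} we get
\begin{equation}\label{eq-seg-energy}
\int u_1\,dV_1\leq E(\phi_1)-E(\phi_0)\leq\int u_0\,dV_0.
\end{equation}

Now fix a test configuration. A continuous $S^1$-invariant weight on $\lcal$ gives weights $\Psi_t$ on $L$ for $t\geq0$, with $|\Psi_t-\Psi_0|\leq Ct+O(1)$. For a psh weight $\phi$ on $L$, the ray $R_t\phi$ is the supremum of the subgeodesics with
$$\limsup_{t\to0}\psi_t\leq\phi,\qquad\psi_t\leq\Psi_t+O(1).$$
The operator $R_t$ is monotone and commutes with adding constants. The subgeodesic $\phi-Ct$ is a competitor, and every competitor is convex in $t$ with slope at most $C$. Hence
\begin{equation}\label{eq-speed}
\phi-Ct\leq R_t\phi\leq\phi+Ct.
\end{equation}

For smooth positively curved $\phi$, this is the ray of Phong-Sturm \cite{PS}. It is itself a competitor, and
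\begin{equation}\label{eq-ray-energy}
E(R_t\phi)=E(\phi)+bt,
\end{equation}
see \cite[\S2.4]{Ber} and \cite{BHJ19}. For general $\phi$, choose smooth positively curved weights $\phi^j$ decreasing to $\phi$. Then $\lim R_t\phi^j$ is a competitor which dominates $R_t\phi$, so it equals $R_t\phi$. Thus $R_t\phi$ is always a competitor, and so it extends to a psh weight on $\lcal$ over the unit disk. Also, \eqref{eq-ray-energy} holds whenever $\phi$ has finite energy.

The ray is maximal. Namely, suppose that a subgeodesic on an interval is bounded by the ray at the finite endpoints, and by $\Psi_t+O(1)$ if the interval is infinite. Then it is bounded by the ray throughout, because their maximum glues to the rest of the ray and gives a competitor. In particular,
\begin{equation}\label{eq-semigroup}
R_h(R_t\phi)\leq R_{t+h}\phi.
\end{equation}

For $\phi$ of Poincar\'e type, the velocity of the ray is the bounded function
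$$u=\lim_{t\to0}\frac{R_t\phi-\phi}{t}=\inf_{t>0}\frac{R_t\phi-\phi}{t}$$
on $M$. By \eqref{eq-concave} and \eqref{eq-ray-energy},
\begin{equation}\label{eq-u-lower}
\int u\,dV\geq b.
\end{equation}

\section{sweeping the shells}\label{sec-sweep}

For an $F$-valued $n$-form $f$, define $|f|^2$ by $|f|^2dV=(\sqrt{-1})^{n^2}f\wedge\bar fe^{-\Phi}$. For an open set $V$, let $\rho^V(x)$ be the supremum of $|f(x)|^2$ over the holomorphic forms on $V$ of unit norm. It decreases as $V$ grows.

We start with a localization lemma which needs no bound on the injectivity radius. Its proof is a weighted estimate of Agmon type, compare \cite{Del}.

\begin{lem}\label{lem-local}
Let $(N,\omega)$ be a K\"ahler manifold which admits some complete K\"ahler metric, and let $\Phi$ be a smooth weight with $dd^c\Phi\geq k\omega/2$. If $r\geq k^{-1/2}$ and $V\supset B(x,r)$, then
$$0\leq\rho^V(x)-\rho^N(x)\leq Ce^{-cr\sqrt k}\rho^{B(x,r/4)}(x),$$
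where $c,C$ depend only on $n$.
\end{lem}
\begin{proof}
By the H\"ormander-Demailly theorem \cite{Dem}, a $\dbar$-closed $L^2$ form of type $(n,q)$, $q\geq1$, has a $\dbar$-primitive whose norm is at most $Ck^{-1/2}$ times its own. Apply this with $q=1,2$, after splitting an $(n,1)$-form $\alpha$ along $\ker\dbar$ and its orthogonal complement. We get
\begin{equation}\label{eq-gap}
k\|\alpha\|^2\leq C(\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2)
\end{equation}
on the intersection of the domains of $\dbar$ and $\dbar^*$.

Let $f$ be holomorphic on $V$ with unit norm. Let $\chi$ be a cut-off function equal to $1$ on $B(x,r/2)$ and to $0$ outside $B(x,3r/4)$, with $0\leq\chi\leq1$ and $|d\chi|\leq4/r$. Write $\chi f=f'+v$, where $f'$ is holomorphic on $N$ and $v$ is orthogonal to the holomorphic forms. Then $\|f'\|\leq1$. Since $\dbar$ has closed range, $v=\dbar^*\alpha$ for some $\alpha$ with $\dbar\alpha=0$.

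Put $w=\exp(-\kappa\sqrt k\min\{d(x,\cdot),r\})$, where $\kappa>0$ is small. Multiplication by this bounded Lipschitz function preserves both domains. By \eqref{eq-gap},
$$k\|w\alpha\|^2\leq C\|wv\|^2+C\kappa^2k\|w\alpha\|^2,$$
so $\sqrt k\|w\alpha\|\leq C\|wv\|$. On the other hand,
$$\|wv\|^2=\langle\dbar(w^2v),\alpha\rangle\leq\big(\|w\dbar v\|+C\kappa\sqrt k\|wv\|\big)\|w\alpha\|.$$
For small $\kappa$ it follows that $\|wv\|\leq Ck^{-1/2}\|w\dbar v\|\leq Ce^{-\kappa r\sqrt k/2}$.

So $v$, which is holomorphic on $B(x,r/4)$, has norm at most $Ce^{-\kappa r\sqrt k/4}$ there. Therefore
$$|f(x)|\leq\rho^N(x)^{1/2}+Ce^{-\kappa r\sqrt k/4}\rho^{B(x,r/4)}(x)^{1/2}.$$
We square this and use $\rho^N\leq\rho^{B(x,r/4)}$.
\end{proof}

From now on $r=(\log k)^2/\sqrt k$, so that $e^{-cr\sqrt k}=O(k^{-\infty})$. Fix $x\in M$, with $U$, $\widetilde U$ and $\tilde x$ as in section \ref{sec-setup}. On the cover there are no shells.

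\begin{lem}\label{lem-cover}
Let $V\subset\widetilde U$ be an open set containing $B(\tilde x,r/4)$. For the weight $k\phi+\sigma_\theta$,
$$\rho^V(\tilde x)=k^n+(\Lambda\Theta_\theta-\tfrac12S)(x)\,k^{n-1}+O(k^{n-2}),$$
uniformly in $x$, $V$ and $\theta\in[0,1]^\ell$.
\end{lem}
\begin{proof}
We work in quasi-coordinates. After a linear change of coordinates and a change of holomorphic frames, we have $\phi=|\zeta|^2+O(|\zeta|^3)$, and both $\phi$ and $\sigma_\theta$ are uniformly bounded in $C^\infty$. The mean value inequality at scale $k^{-1/2}$ gives $\rho^{B(\tilde x,r/16)}(\tilde x)\leq Ck^n$.

Using a cut-off function at a small fixed radius, glue $\phi$ to $\log(1+|\zeta|^2)$ and $\sigma_\theta$ to $0$. This gives a positively curved weight on $\ocal(1)\to\PP^n$ and a weight on the trivial bundle. They range over a bounded set in $C^\infty$, and the curvature of the first is uniformly positive. The Bergman kernel of $\PP^n$ for these data has the stated expansion at $\zeta=0$, uniformly over such a set, by \cite[Theorems 4.1.1 and 4.1.2]{MM}.

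Now apply lemma \ref{lem-local} with radius $r/4$, on $\PP^n$ and on $\widetilde U$. The latter is a product of disks and half-planes, so it has a complete K\"ahler metric. Both the kernel of $\PP^n$ and $\rho^V(\tilde x)$ differ from $\rho^{B(\tilde x,r/4)}(\tilde x)$ by $O(k^{-\infty})$.
\end{proof}

The next lemma is the general form of the computation in the introduction. The modes $z^{a+\theta}$, for all $a$ and all $\theta$, together make up the continuous spectrum of the cover. This is the Bloch-Floquet decomposition.

\begin{lem}\label{lem-floquet}
Let $B\Subset U\setminus D$ be an open neighborhood of $x$, and let $\widetilde B$ be its preimage in $\widetilde U$. For $\theta\in[0,1]^p$, let $\varrho_\theta$ be the Bergman kernel of $B$ for the weight $k\phi-\sum_{i\leq p}\theta_i\log|z_i|^2$. Then
$$\int\varrho_\theta(x)\,d\theta=\rho^{\widetilde B}(\tilde x),$$
where the right side is taken for the weight $k\phi$.
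\end{lem}
\begin{proof}
Let $A_\theta$ be the space of holomorphic forms $h$ on $\widetilde B$ which satisfy $a^*h=e^{2\pi\sqrt{-1}a\cdot\theta}h$ for all $a\in\Z^p$ and are square integrable on a fundamental domain. Multiplication by $z^\theta=\prod z_i^{\theta_i}$ identifies the Bergman space of $B$ with $A_\theta$, and preserves pointwise norms.

Let $f$ be holomorphic and square integrable on $\widetilde B$. By Parseval's identity, the Fourier series $f_\theta=\sum_ae^{-2\pi\sqrt{-1}a\cdot\theta}a^*f$ defines an element of $A_\theta$ for almost every $\theta$, and
$$f=\int f_\theta\,d\theta,\qquad\|f\|^2=\int\|f_\theta\|^2d\theta.$$
Since $|f_\theta(\tilde x)|\leq\varrho_\theta(x)^{1/2}\|f_\theta\|$, the Cauchy-Schwarz inequality gives $\rho^{\widetilde B}(\tilde x)\leq\int\varrho_\theta(x)d\theta$.

Conversely, fix a unit vector in the fiber at $\tilde x$, and let $h_\theta\in A_\theta$ represent evaluation at $\tilde x$. Since $B$ is relatively compact, $z^{-\theta}h_\theta$ depends continuously on $\theta$. Put $f=\int h_\theta\,d\theta$. By Parseval's identity again, both $f(\tilde x)$ and $\|f\|^2$ equal $\int\varrho_\theta(x)d\theta$. This gives the opposite inequality.
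\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main-sweep}]
By lemma \ref{lem-local} on $M$,
\begin{equation}\label{eq-localM}
0\leq\rho_{k,\theta}^{B(x,r)}(x)-\rho_{k,\theta}(x)\leq O(k^{-\infty})\,\rho_{k,\theta}^{B(x,r/4)}(x).
\end{equation}
If $\sigma(x)\leq k^{1/3}$, then $r$ is much smaller than $1/\sigma(x)$. So $B(\tilde x,r)$ maps isomorphically onto $B(x,r)$, and the first statement follows from lemma \ref{lem-cover}.

Now let $x$ be arbitrary, and let $B$ be $B(x,r)$ or $B(x,r/4)$. Since $\omega\geq c\,\omega_X$, we have $|z-x|\leq Cr$ on $B$. The function $\sigma_\theta+\sum_{i\leq p}\theta_i\log|z_i|^2$ is smooth on $\overline U$. So on $B$ it differs from the real part of an affine holomorphic function by $O(r^2)$. It follows that $\rho^B_{k,\theta}(x)=(1+O(r^2))\varrho_\theta(x)$. By lemma \ref{lem-floquet}, and by lemma \ref{lem-cover} with $V=\widetilde B$ and $\theta=0$,
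$$\int\rho^B_{k,\theta}(x)\,d\theta=(1+O(r^2))(k^n+O(k^{n-1})).$$
Integrating \eqref{eq-localM} in $\theta$ gives the second statement.
\end{proof}

Since $0<\theta_i<1$ and $\phi-\phi_X=O(\log\sigma)$, a holomorphic $kL$-valued $n$-form on $M$ is square integrable for $k\phi+\sigma_\theta$ exactly when it has at most simple poles along $D$. So for every $\theta$ the Bergman space is
$$\hcal_k=H^0(X,K_X+D+kL).$$

Let $T\subset G_\phi$ be a compact torus, possibly trivial, and choose the $\sigma_i$ to be $T$-invariant. The weight spaces $\hcal_k^\mu$ are then orthogonal, and the weights which occur satisfy $|\mu|\leq Ck$. We denote their Bergman kernels by $\rho^\mu_{k,\theta}$. These depend continuously on $\theta\in(0,1)^\ell$ in $L^1(\log\sigma\,dV)$. Finally, define $\nu_{k,\theta}$ by
$$\nu_{k,\theta}\,dV=\rho_{k,\theta}\,dV-\frac{(k\omega+\Theta_\theta)^n}{n!}.$$

\begin{cor}\label{cor-average}
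Let $v=O(\log\sigma)$ be measurable and $\eta\in\tfr$. As $k\to\infty$,
\begin{align}
k^{-n}\iint|\nu_{k,\theta}|\,dVd\theta&\to0,\label{eq-av1}\\
k^{1-n}\iint v\,\nu_{k,\theta}\,dVd\theta&\to-\frac12\int vS\,dV,\label{eq-av2}\\
k^{-n}\iint v\sum_\mu\Big(1+\frac{\mu(\eta)}k\Big)\rho^\mu_{k,\theta}\,dVd\theta&\to\int v(1+m_\eta)\,dV.\label{eq-av3}
\end{align}
\end{cor}
\begin{proof}
On $\{\sigma\leq k^{1/3}\}$ we have $\nu_{k,\theta}=-\frac12Sk^{n-1}+O(k^{n-2})$. On the complement, $\int|\nu_{k,\theta}|d\theta=O(k^n)$ and $\int\nu_{k,\theta}d\theta=O(k^{n-1}(\log k)^4)$. So \eqref{eq-av1} and \eqref{eq-av2} follow from \eqref{eq-thin}.

For the last statement, differentiate the measure $\rho_{k,\theta}dV$ along $Y_\eta$, using an orthonormal basis of weight vectors. This gives
$$\sum_\mu\mu(\eta)\rho^\mu_{k,\theta}=(km_\eta+Y_\eta\sigma_\theta+\operatorname{div}Y_\eta)\rho_{k,\theta}+Y_\eta\rho_{k,\theta}.$$
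On compact subsets of $M$, Cauchy's estimates at scale $k^{-1/2}$ give $|d\rho_{k,\theta}|\leq Ck^{n+1/2}$. So $k^{-n-1}\int\sum\mu(\eta)\rho^\mu_{k,\theta}d\theta\to m_\eta$ pointwise. These functions are uniformly bounded on $M$ by theorem \ref{thm-main-sweep}, and \eqref{eq-av3} follows by dominated convergence.
\end{proof}

\section{lower bound}\label{sec-lower}

We use the positivity of direct images, due to Berndtsson, P\u aun and Takayama \cite{PT}, in the following form. See \cite[Theorem 21.1 and Proposition 25.1]{HPS}.

\begin{theo}\label{thm-direct}
Let $\pi:\mathcal Y\to\Omega$ be a projective surjective morphism from a connected complex manifold to a domain in $\C$. Let $\Phi$ be a psh weight on a line bundle $\mathcal F$ over $\mathcal Y$, with multiplier ideal $\mathcal I(\Phi)$. Then the fiberwise $L^2$ metric agrees almost everywhere with a semipositively curved singular hermitian metric on $\pi_*((K_{\mathcal Y/\Omega}+\mathcal F)\otimes\mathcal I(\Phi))$. The determinant of a bundle with such a metric has a psh weight.
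\end{theo}

Semipositivity means that $\log|\cdot|$ is subharmonic on local holomorphic sections of the dual bundle. So it passes to orthogonal holomorphic direct summands.

\begin{prop}\label{prop-ray}
Let $\phi$ be of Poincar\'e type and $T\subset G_\phi$ a compact torus. Let $u$ be the velocity at $\phi$ of the ray of a $T$-equivariant test configuration. Then
\begin{equation}\label{eq-moments}
\int u\,dV=b,\qquad\int u\,m_\eta\,dV=\langle\lcal,\eta\rangle\quad(\eta\in\tfr),
\end{equation}
and
\begin{equation}\label{eq-slope}
\DF(\xcal,\lcal)\geq-\int u(S-\bar S)\,dV.
\end{equation}
\end{prop}
\begin{proof}
We first reduce to the case where $\xcal$ is smooth. Take an equivariant resolution $q:\xcal'\to\xcal$ which is an isomorphism away from the central fiber, and an invariant exceptional divisor $Z$ with $-Z$ $q$-ample. For small rational $\epsilon>0$, $(\xcal',q^*\lcal-\epsilon Z)$ is a test configuration.

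Its reference weights differ from $\Psi_t$ by at most $C\epsilon t+O(1)$. So its ray differs from $R_t\phi$ by at most $C\epsilon t$, and its velocity differs from $u$ by at most $C\epsilon$. In each $T$-weight space the numbers $\lambda_j$ change by at most $C\epsilon k$. The intersection numbers converge to those of $(\xcal,\lcal)$ by the projection formula. Thus all terms in the proposition converge as $\epsilon\to0$, and we may assume that $\xcal$ is smooth.

For small $\delta\in\Q^\ell$, the weight $\phi+\sum\delta_i\gamma_i$ on $L+\sum\delta_iD_i$ is of Poincar\'e type, and $(\xcal,\lcal+\sum\delta_i\dcal_i)$ is a test configuration for this polarization. Let $\phi^\delta_t$ be the corresponding ray and $u^\delta$ its velocity. A convex combination of competitors is a competitor, so $u^\delta(x)$ is concave in $\delta$. It is uniformly bounded by \eqref{eq-speed}. Hence, for rational $\theta\in(0,1)^\ell$,
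\begin{equation}\label{eq-lip}
|u^{\theta/k}-u|\leq C/k\quad\text{on }M.
\end{equation}

Let $k$ be large and divisible. The weights
\begin{equation}\label{eq-Phi}
\Phi_t=k\phi_t^{\theta/k}+\sum(1-\theta_i)\log|s_i|^2
\end{equation}
define a psh weight on $k\lcal+\dcal$ over the unit disk. Its multiplier ideal is trivial away from the central fiber. The norm which $\Phi_0$ induces on $\hcal_k$ is the one that defines $\rho_{k,\theta}$.

Put $\ecal_k=\pi_*(K_{\xcal/\PP^1}+\dcal+k\lcal)$. Fix a basis of $\hcal_k^\mu$, and let $e^{-f(t)}$ be the determinant of its Gram matrix for $\Phi_t$. By dominated convergence, $f$ is continuous and
$$f'(0)=k\int u^{\theta/k}\rho^\mu_{k,\theta}\,dV.$$
The wedge product of the basis is a meromorphic section of $\det\ecal_k^\mu$ with no zero or pole away from $0$. Its order at $0$ is therefore $\deg\ecal_k^\mu$. Let $d$ be its order as a section of the determinant of the subsheaf cut out by the multiplier ideal. Then $d\leq\deg\ecal_k^\mu$.

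By theorem \ref{thm-direct}, $f(t)-dt$ is subharmonic in $\tau$ across $0$. So it is convex in $t$ and bounded above as $t\to\infty$, which forces $f'(0)\leq d$. We have shown that
\begin{equation}\label{eq-quantum}
k\int u^{\theta/k}\rho^\mu_{k,\theta}\,dV\leq\deg\ecal^\mu_k.
\end{equation}
By the Riemann-Roch theorem on $\xcal$ and on $\PP^1$,
\begin{equation}\label{eq-rr}
\deg\ecal_k=bk^{n+1}+\frac{(\frac12K_{\xcal/\PP^1}+\dcal)\cdot\lcal^n}{n!}k^n+O(k^{n-1}).
\end{equation}

Let $\eta\in\tfr$ be so small that $1+\mu(\eta)/k\geq0$ for all weights which occur. Multiply \eqref{eq-quantum} by $k^{-n-1}(1+\mu(\eta)/k)$ and sum over $\mu$. By \eqref{eq-lip}, we may replace $u^{\theta/k}$ by $u$ with an error $O(1/k)$. The resulting inequality extends to all $\theta$ by continuity. Integrating in $\theta$ and using \eqref{eq-av3}, we get
$$\int u(1+m_\eta)\,dV\leq b+\langle\lcal,\eta\rangle.$$
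For $\eta=0$, this and \eqref{eq-u-lower} give the first identity in \eqref{eq-moments}. Using $\pm\eta$ then gives the second.

Finally, sum \eqref{eq-quantum} over $\mu$. Apply \eqref{eq-u-lower} to the ray $\phi_t^{\theta/k}$, and use \eqref{eq-lip} only in the term containing $\nu_{k,\theta}$. This gives
\begin{align*}
\deg\ecal_k&\geq k\int u^{\theta/k}\frac{(k\omega+\Theta_\theta)^n}{n!}+k\int u^{\theta/k}\nu_{k,\theta}\,dV\\
&\geq\frac{(k\lcal+\sum\theta_i\dcal_i)^{n+1}}{(n+1)!}+k\int u\,\nu_{k,\theta}\,dV-C\int|\nu_{k,\theta}|\,dV.
\end{align*}
The last line is continuous in $\theta$, so we may integrate it over the cube. Each $\theta_i$ has mean $\frac12$. By \eqref{eq-av1} and \eqref{eq-av2},
$$\deg\ecal_k\geq bk^{n+1}+\frac12\Big(\frac{\dcal\cdot\lcal^n}{n!}-\int uS\,dV\Big)k^n+o(k^n).$$
Comparing with \eqref{eq-rr}, we find
$$\frac{(K_{\xcal/\PP^1}+\dcal)\cdot\lcal^n}{n!}\geq-\int uS\,dV.$$
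Adding $\bar Sb=\bar S\int u\,dV$ gives \eqref{eq-slope}.
\end{proof}

For segments, the degree of the direct image is replaced by the derivative at the other endpoint.

\begin{prop}\label{prop-segment}
Let $\phi_0,\phi_1$ be weights of Poincar\'e type, invariant under a compact torus $T\subset G$. Let $u_0,u_1$ be the velocities of the geodesic between them, and let $m_{\eta,j}$ be the Hamiltonian of $\eta\in\tfr$ for $\phi_j$. Then
$$\int u_0\,dV_0=E(\phi_1)-E(\phi_0)=\int u_1\,dV_1,$$
and
$$\int u_0(S_0-\bar S-m_{\eta,0})\,dV_0\geq\int u_1(S_1-\bar S-m_{\eta,1})\,dV_1.$$
\end{prop}
\begin{proof}
Let $\phi^\delta_t$ be the geodesic between the weights $\phi_j+\sum\delta_i\gamma_i$, with velocities $u_0^\delta,u_1^\delta$. Then $u_0^\delta$ is concave and $u_1^\delta$ is convex in $\delta$. By \eqref{eq-barrier}, both are within a uniform constant of $\phi_1-\phi_0=O(\log\sigma)$. So \eqref{eq-lip} holds for both.

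Define $\Phi_t$ by \eqref{eq-Phi}, and $f(t)$ as before. The function $f$ is continuous on $[0,1]$. It is convex by theorem \ref{thm-direct}, applied to the product of $X$ with an annulus. Its one-sided derivatives at the endpoints can again be computed by dominated convergence, because $e^{-\sigma_\theta}$ decays faster than any power of $\sigma$. The inequality $f'(0)\leq f'(1)$ reads
\begin{equation}\label{eq-quantum2}
\int u_0^{\theta/k}\rho^\mu_{k,\theta,0}\,dV_0\leq\int u_1^{\theta/k}\rho^\mu_{k,\theta,1}\,dV_1,
\end{equation}
where the last index refers to the endpoint.

As in the previous proof, \eqref{eq-av3} gives
$$\int u_0(1+m_{\eta,0})\,dV_0\leq\int u_1(1+m_{\eta,1})\,dV_1$$
for small $\eta$. Together with \eqref{eq-seg-energy}, this proves the first statement. It also shows that $\int u_0m_{\eta,0}\,dV_0=\int u_1m_{\eta,1}\,dV_1$ for all $\eta\in\tfr$.

Now sum \eqref{eq-quantum2} over $\mu$, and apply \eqref{eq-seg-energy} to the geodesic $\phi_t^{\theta/k}$. We get
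$$\int u_0^{\theta/k}\nu_{k,\theta,0}\,dV_0\leq\int u_1^{\theta/k}\nu_{k,\theta,1}\,dV_1.$$
Multiply by $k^{1-n}$, use \eqref{eq-lip}, and integrate in $\theta$. By \eqref{eq-av1} and \eqref{eq-av2}, the limit is $\int u_0S_0\,dV_0\geq\int u_1S_1\,dV_1$. The second statement follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main-calabi}]
Let $\phi^j$ be a regularized maximum of $\phi$ and $\phi_X-j$. It is a smooth positively curved weight on $X$ with $\phi^j\geq\phi$. It equals $\phi$ on an open set $M_j$, and these sets exhaust $M$. Let $dV^j$ be its volume form and $u^j$ the velocity of its ray.

By Hisamoto's theorem \cite{His}, the push-forward of $dV^j$ by $u^j$ is the measure $\lim_kk^{-n}\sum_i\delta_{\lambda_i/k}$. In particular $\int u^jdV^j=b=\int u\,dV$. The functions $u^j$ are uniformly bounded, and $u^j\geq u$ on $M_j$. The mass of $X\setminus M_j$ is the same for $dV^j$ and $dV$, and tends to $0$. Hence $\int_{M_j}|u^j-u|\,dV\to0$, and the push-forward of $dV$ by $u$ is the same measure.

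So $\|u-\bar u\|_{L^2}=\|\lcal\|$, where $\bar u$ is the mean of $u$. The theorem follows from \eqref{eq-slope} and the Cauchy-Schwarz inequality.
\end{proof}

\section{the equality case}\label{sec-equality}

In this section $\phi$ is extremal, $\xi$ is its extremal field, and $T$ is the closure of $\exp(\R\xi)$.

\begin{lem}\label{lem-variation}
Let $u$ be one of the following:
\begin{itemize}
\item[(a)] the velocity at $\phi$ of the ray of a $T$-equivariant test configuration with $\DF(\xcal,\lcal)+\langle\lcal,\xi\rangle=0$;
\item[(b)] the initial velocity of the geodesic from $\phi$ to an extremal weight $\phi_1$ with the same extremal field.
\end{itemize}
Then $u=m_\eta$ almost everywhere, for some $\eta\in\gfr_\phi$.
\end{lem}
\begin{proof}
Let $f\in C_c^\infty(M)$ be real and $T$-invariant. For small $\epsilon>0$, the weight $\phi+\epsilon f$ is $T$-invariant and of Poincar\'e type. Let $dV^\epsilon$ be its volume form, and let $u^\epsilon$ be the velocity of the ray, or of the geodesic to $\phi_1$, which starts from it. By proposition \ref{prop-ray} in case (a), and by proposition \ref{prop-segment} in case (b),
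\begin{equation}\label{eq-perturbed}
\int u^\epsilon(S^\epsilon-\bar S-m^\epsilon_\xi)\,dV^\epsilon\geq0.
\end{equation}

We claim that $u^\epsilon\to u$ in $L^1(dV)$. Let $\phi_t$ be the unperturbed ray or geodesic. By monotonicity of the envelopes, the perturbed one differs from it by at most $\epsilon\sup|f|$. So, for each fixed $t\in(0,1)$,
$$u^\epsilon\leq\frac{\phi_t-\phi+2\epsilon\sup|f|}{t}.$$
Hence $\limsup u^\epsilon\leq u$ pointwise. The differences $u^\epsilon-u$ are uniformly bounded by \eqref{eq-speed} or \eqref{eq-barrier}, so their positive parts tend to $0$ in $L^1$. On the other hand, $\int u^\epsilon dV^\epsilon$ equals $b$ in case (a) and $E(\phi_1)-E(\phi+\epsilon f)$ in case (b). In both cases $\int(u^\epsilon-u)\,dV\to0$, and the claim follows.

The integrand in \eqref{eq-perturbed} vanishes outside the support of $f$. Dividing by $\epsilon$ and using \eqref{eq-linear}, we get $\int u\,\LL f\,dV\leq0$. Replacing $f$ by $-f$ gives equality. Since $u$, $\LL$ and $dV$ are $T$-invariant, averaging over $T$ extends this to all $f\in C_c^\infty(M)$. So $\LL u=0$, and lemma \ref{lem-kernel} applies.
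\end{proof}

We next show that the whole ray is generated by $\eta$. Since the ray is not known to be smooth, we approximate it from below by an Euler scheme inside the orbit of $\phi$.

\begin{lem}\label{lem-euler}
In case (a), $R_t\phi=(g_t^\eta)^*\phi$ for all $t>0$.
\end{lem}
\begin{proof}
Let $g\in G_\phi^\C$. The weight $g^*\phi$ is extremal with field $\xi$, so lemma \ref{lem-variation} applies to it. The velocity of its ray is therefore $g^*m_\zeta$ almost everywhere, for some $\zeta\in\gfr_\phi$. By \eqref{eq-speed} and \eqref{eq-moments}, $|\zeta|\leq C$ and $\int m_\zeta\,dV=b$, with $C$ independent of $g$.

For $h>0$ put $g'=g_h^\zeta g$. By \eqref{eq-flow} and the convexity of the ray,
$$g'^*\phi\leq g^*\phi+h\,g^*m_\zeta+Ch^2\leq R_h(g^*\phi)+Ch^2,\qquad E(g'^*\phi)=E(g^*\phi)+bh.$$
The inequality between the outer terms holds almost everywhere, hence everywhere, as both are psh.

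Fix $t$. Start from the identity and repeat this step $N$ times with $h=t/N$. By \eqref{eq-semigroup}, we obtain $g_N\in G_\phi^\C$ with
$$g_N^*\phi\leq R_t\phi+Ct^2/N,\qquad E(g_N^*\phi)=E(\phi)+bt.$$
Each $g_N$ is a product of $N$ elements within $Ct/N$ of the identity, so the $g_N$ stay in a compact set. By the polar decomposition, $g_N^*\phi=(g_t^{\zeta_N})^*\phi$ for a bounded sequence $\zeta_N\in\gfr_\phi$, and $\int m_{\zeta_N}dV=b$ by \eqref{eq-flow}.

Let $\zeta_\infty$ be a limit point. Then $(g_t^{\zeta_\infty})^*\phi\leq R_t\phi$, and the two sides have the same energy by \eqref{eq-ray-energy}. So they are equal.

The subgeodesic $(g_s^{\zeta_\infty})^*\phi$ thus agrees with the ray at $s=0$ and $s=t$. By maximality it lies below the ray in between, so $m_{\zeta_\infty}\leq u$. Both functions have integral $b$. Hence $\zeta_\infty=\eta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main-stable}]
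Since $S-\bar S=m_\xi$, the inequality follows from \eqref{eq-moments} and \eqref{eq-slope}. For a product configuration, inverting the $\C^*$-action changes the sign of both terms. So equality holds for products.

Suppose now that equality holds for $(\xcal,\lcal)$. Let $(\xcal_d,\lcal_d)$ be its normalized base change by $\tau\mapsto\tau^d$. The velocity of its ray is $du$, so $\langle\lcal_d,\xi\rangle=d\langle\lcal,\xi\rangle$. For divisible $d$ we have, by \cite[\S7.3]{BHJ17},
$$\frac1d\DF(\xcal_d,\lcal_d)=\DF(\xcal,\lcal)-\frac{(\xcal_0-\xcal_{0,\mathrm{red}})\cdot\lcal^n}{n!}.$$
The inequality for $(\xcal_d,\lcal_d)$ shows that the central fiber $\xcal_0$ is reduced.

Replacing $L$ by a multiple, we may assume that $\lcal$ is a line bundle. A nonzero $s\in H^0(X,kL)$ gives a meromorphic section $\bar s$ of $k\lcal$, constant over $\PP^1\setminus0$. Put
$$\ord(s)=\min_Z\ord_Z\bar s,$$
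where $Z$ runs over the components of $\xcal_0$. As $\xcal$ is normal and $\xcal_0$ is reduced, this function defines the filtration of the section ring which corresponds to $(\xcal,\lcal)$.

Let $\eta$ be as in lemma \ref{lem-euler}, and let $\wt(s)$ be the least $\eta$-weight occurring in $s$. Since the section ring is a domain, $\wt(ss')=\wt(s)+\wt(s')$. We show that $\ord=\wt$.

Let $s\in H^0(X,kL)$ be an $\eta$-weight vector, and fix a nonzero weight vector $s'\in H^0(X,k'L)$ which vanishes on $D$. For each $j\geq1$, the function $|s^js'|^2e^{-(jk+k')\phi}$ is bounded on $M$. Since $(g_t^\eta)^*\phi=R_t\phi\leq\Psi_t+C$, we get
$$|s^js'|^2e^{-(jk+k')\Psi_t}\leq C_j\,e^{-t(j\wt(s)+\wt(s'))}.$$
Thus $j\ord_Z\bar s+\ord_Z\bar s'\geq j\wt(s)+\wt(s')$ for every $Z$. Letting $j\to\infty$ gives $\ord(s)\geq\wt(s)$. By decomposing into weight vectors, we get the same inequality for all $s$.

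Apply \eqref{eq-moments} to the torus generated by $\eta$ and to the trivial test configuration twisted by one fiber, whose velocity is $1$. It shows that the sum of the $\eta$-weights on $H^0(X,kL)$ is
$$k^{n+1}\int m_\eta\,dV+o(k^{n+1})=bk^{n+1}+o(k^{n+1}).$$
So this sum differs from $\deg\pi_*(k\lcal)$ by $o(k^{n+1})$.

Suppose that $\ord(s)\geq\wt(s)+c$ for some $s\in H^0(X,kL)$ and $c>0$. Then $\ord\geq\wt+jc$ on the subspace
$$V_j=s^jH^0(X,jkL)\subset H^0(X,2jkL).$$
Choose a basis $(e_i)$ of $H^0(X,2jkL)$ which is adapted to the filtration by $\wt$ and contains a basis of $V_j$. The order at $0$ of its wedge product is the degree of the direct image, so
$$\deg\pi_*(2jk\lcal)\geq\sum\ord(e_i)\geq\sum\wt(e_i)+jc\dim V_j.$$
The last term has order $j^{n+1}$, which contradicts the previous paragraph.

Hence $\ord=\wt$. In particular, $\eta$ has integer weights and generates a $\C^*$-action on $(X,D,L)$. This action commutes with $T$, because $\xi$ is central in $\gfr_\phi$. An ample test configuration is determined by its filtration \cite[\S2.5]{BHJ17}, so $(\xcal,\lcal)$ is the product configuration of this action.
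\end{proof}

\section{uniqueness}\label{sec-unique}

We first choose a preferred point in each orbit, as is done in the compact case in \cite{BB}.

\begin{lem}\label{lem-normal}
Let $\phi$ be extremal. After replacing $\phi$ by $g^*\phi$ for some $g\in G_\phi^\C$, we have $E(\phi)=0$, and $\int m_\eta\,\omega_X^n=0$ for every $\eta\in\gfr_\phi$ with $\int m_\eta\,dV=0$.
\end{lem}
\begin{proof}
The group $G_\phi^\C$ contains the scalars, so we may assume $E(\phi)=0$. By \eqref{eq-flow}, the points of the orbit with zero energy are the weights $(g_1^\eta)^*\phi$ with $\int m_\eta\,dV=0$. A nonzero function of mean zero is positive somewhere. By compactness of the unit sphere, there is a compact set $Q\subset M$ such that $\max_Qm_\eta\geq c|\eta|$ for all these $\eta$.

The mean of an $\omega_X$-psh function with respect to $\omega_X^n$ differs from its supremum by a bounded amount. So \eqref{eq-flow} gives
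$$\int\big((g_1^\eta)^*\phi-\phi_X\big)\,\omega_X^n\geq c|\eta|-C.$$
The left side is continuous in $\eta$, and therefore attains its minimum. Replace $\phi$ by a minimizer. This conjugates $G_\phi$ inside $G_\phi^\C$ and does not change the orbit. Differentiating along the curves $(g_t^\eta)^*\phi$ of zero energy gives the statement.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main-unique}]
Let $\phi_0,\phi_1$ be weights for $\omega_0,\omega_1$, with extremal fields $\xi_0,\xi_1$. The maximal compact tori of the connected group $G$ are conjugate. So, by lemma \ref{lem-torus}, we may move $\phi_1$ by an element of $G$ and assume that $G_{\phi_0}$ and $G_{\phi_1}$ have a common maximal torus $T'$. Its Lie algebra $\tfr'$ contains $\xi_0$ and $\xi_1$.

Let $(\xcal_\eta,\lcal_\eta)$ be the product configuration of an integral element $\eta\in\tfr'$. By theorem \ref{thm-main-stable},
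$$\langle\lcal_\eta,\xi_0\rangle=-\DF(\xcal_\eta,\lcal_\eta)=\langle\lcal_\eta,\xi_1\rangle.$$
The pairing
$$\langle\lcal_\eta,\zeta\rangle=\lim k^{-n-2}\sum_\mu\mu(\eta)\mu(\zeta)\dim H^0(X,kL)^\mu$$
is the $L^2$ product of the Hamiltonians of $\eta$ and $\zeta$ for any smooth positively curved $T'$-invariant weight. It is positive definite on $\tfr'$. Hence $\xi_0=\xi_1$.

Normalize $\phi_0$ and $\phi_1$ by lemma \ref{lem-normal}. This does not change the extremal field. Let $u_0,u_1$ be the velocities of the geodesic between them. By lemma \ref{lem-variation}, applied to this geodesic and to its reverse, $u_j$ is almost everywhere the Hamiltonian of an element of $\gfr_{\phi_j}$. By proposition \ref{prop-segment}, $\int u_j\,dV_j=0$. So
$$\int u_0\,\omega_X^n=\int u_1\,\omega_X^n=0.$$

Put $w=\phi_1-\phi_0$. Since $u_0\leq w\leq u_1$ by \eqref{eq-barrier}, the three functions agree almost everywhere. Therefore, by Gaffney's theorem,
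$$0=\int w\,(\omega_0^n-\omega_1^n)=\sum_{j=0}^{n-1}\int dw\wedge d^cw\wedge\omega_0^j\wedge\omega_1^{n-1-j}.$$
Thus $w$ is constant and $\omega_0=\omega_1$.
\end{proof}

\end{document}
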